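\documentclass{article}

\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{define}{Definition}[section]
\newtheorem{thm}[define]{Theorem}
\newtheorem{lemma}[define]{Lemma}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\dnf}{dnf}
\DeclareMathOperator{\cnf}{cnf}
\DeclareMathOperator{\bl}{bl}

\begin{document}

\title{Decision tree size via matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  How large can the smallest decision tree of a Boolean function be
  if the function has both a DNF and a CNF of size at most $N$?
  Ehrenfeucht and Haussler \cite{EH} gave the upper bound
  $2^{O(\log^2 N \log n)}$ for functions of $n$ variables,
  which is $2^{O(\log^3 N)}$ in terms of $N$ alone.
  Jukna, Razborov, Savick\'y and Wegener \cite{JRSW}
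  found functions requiring $2^{\Omega(\log^2 N)}$ leaves.

  This work closes the gap.
  We show that a non-constant function with a DNF of $a$ terms
  and a CNF of $b$ clauses has a decision tree with at most
  \[
  e \cdot ab \cdot a^{\ln b}
  \]
  leaves, whatever the number of variables.
  Blow-ups of matchings show that the largest possible size is
  $2^{\Theta(\log a \log b)}$ for all $a, b \ge 2$.
  As in Yolov's bound on the size of a blocker \cite{Yolov},
  the proof combines a deletion--contraction recursion
  with a random choice of one vertex from each pair of a matching.
  Here the recursion determines the bias of each choice.

  The method also applies to functions with many values.
  As a consequence, the hardest unsatisfiable hitting formulas with
  at most $m$ clauses have tree-like resolution complexity $m^{\Theta(\log m)}$.
  Both the upper and the lower bound improve on those of \cite{FHRSV}.
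\end{abstract}

\section{Introduction}
\subsection{Previous work}
A decision tree for a Boolean function $f$
gives both a DNF and a CNF for $f$,
with one term or clause per leaf.
When complexity is measured by depth there is a well-known converse:
a function with a DNF of width $p$ and a CNF of width $q$
has a decision tree of depth at most $pq$, see \cite{BI} or \cite[Chapter 14]{Jukna}.

The corresponding question for size is harder.
Let $N$ be the total number of terms and clauses
in a DNF and a CNF for a function of $n$ variables.
Ehrenfeucht and Haussler \cite{EH} showed that
$2^{O(\log^2 N \log n)}$ leaves suffice.
Jukna, Razborov, Savick\'y and Wegener \cite{JRSW} proved
that no polynomial bound holds,
by exhibiting functions that need $2^{\Omega(\log^2 N)}$ leaves.
The number of relevant variables is at most polynomial in $N$
and can be that large,
so these results place the logarithm of the answer
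between $\log^2 N$ and $\log^3 N$.
To the best of our knowledge, it has remained open which order is correct.
An account of both bounds is in \cite[Chapter 14]{Jukna},
and a recent use of the upper bound is in \cite{CDMRS}.

The same gap appears in proof complexity.
Filmus, Hirsch, Riazanov, Smal and Vinyals \cite{FHRSV} proved that
every unsatisfiable hitting formula with $m$ clauses
has a tree-like resolution refutation of size $2^{O(\log^3 m)}$,
and that size $2^{\Omega(\log^{2-\epsilon} m)}$ can be necessary,
for every $\epsilon > 0$.

For monotone functions the minimal DNF and CNF are a clutter and its blocker.
The first of the two duality tests of Fredman and Khachiyan \cite{FK}
builds a decision tree, and their bound for it is again $2^{O(\log^3 N)}$.
Lower bounds for their algorithms were given by Elbassioni \cite{Elb}.
Duality can now be tested in time $N^{O(\sqrt{\log N/\log\log N})}$ \cite{Dual},
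which is optimal under the Exponential Time Hypothesis \cite{KKW}.
That running time is below the lower bound of \cite{JRSW},
so it does not come from a bound on decision trees.

Yolov \cite{Yolov}, extending a theorem of Alekseev \cite{Alekseev} on graphs,
bounded the blocker of a clutter of bounded rank
in terms of its largest matching minor.
His proof has two halves.
A recursion by deletions and contractions, branching over pairs of vertices,
does the counting.
A uniformly random choice of one vertex from each pair
then turns the recorded pairs into a matching minor,
at a cost exponential in the rank.
Matchings are also the extremal examples.

\subsection{New results}
Our argument for decision trees has a similar outline.
The pairs are now the pairs of complementary literals,
as in the encoding of satisfiability in \cite[Section 5]{Yolov}.

\begin{define} [Term and Selection]
  Let $L_i = \{x_i, \overline{x}_i\}$, $1 \le i \le n$, be disjoint pairs.
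  Their elements are called \emph{literals},
  and the partner of a literal $v$ is denoted by $\overline v$.
  A \emph{term} is a set of literals meeting every pair at most once,
  and a \emph{selection} is a term meeting every pair.
  A \emph{cover} is a family of terms such that
  every selection contains one of them.
\end{define}
\noindent
We identify selections with points of $\{0,1\}^n$.
The selections containing a given term form a subcube.

\begin{define} [Decision tree]
  A \emph{decision tree} is a binary tree
  in which every inner node queries a pair not queried above it,
  and the two edges leaving the node carry the two literals of that pair.
  We identify a node with the term read along the path from the root to it.
  The tree \emph{computes} a function $f$ on selections if, for every leaf $\rho$,
  $f$ is constant on the selections containing $\rho$.
  The least number of leaves of such a tree is denoted by $\dt(f)$.
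\end{define}

\begin{define} [DNF and CNF size]
  For a Boolean function $f$, let $\dnf(f)$ be the least number of subcubes
  with union $f^{-1}(1)$, and let $\cnf(f) := \dnf(\neg f)$.
  Let $D(a,b)$ be the maximum of $\dt(f)$ over all Boolean functions,
  of any number of variables, with $\dnf(f) \le a$ and $\cnf(f) \le b$.
\end{define}
\noindent
Negation shows that $D(a,b) = D(b,a)$.
Throughout, $\log$ is the binary logarithm and $\ln$ is the natural one.

Our main result removes the factor $\log n$
from the bound of Ehrenfeucht and Haussler.
\begin{thm}
  \label{thm:main}
  For all integers $a \ge b \ge 2$,
  \[
  \left\lfloor \sqrt{a/\log a} \right\rfloor^{\lfloor \log b \rfloor}
  \;\le\; D(a,b) \;\le\; e \cdot ab \cdot a^{\ln b}.
  \]
  The upper bound holds for all $a, b \ge 1$.
  In particular, $D(a,b) = 2^{\Theta(\log a \log b)}$ for $a, b \ge 2$.
\end{thm}
\noindent
For $a = b$ the order of the lower bound is that of \cite{JRSW}.
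As $a$ and $b$ tend to infinity, the ratio $\log D(a,b)/(\log a \log b)$
lies between $1/2 - o(1)$ and $\ln 2 + o(1) < 0.7$.
We do not determine the exact constant.

The second result allows any number of values.
\begin{thm}
  \label{thm:many}
  Suppose $f$ is a function on $\{0,1\}^n$ with arbitrary range,
  and the cube is covered by $m$ subcubes on each of which $f$ is constant.
  Then $\dt(f) \le (em)^{1 + 2\ln m}$.
  For every $m \ge 3^9$ there is such a function, with at most $m$
  pairwise disjoint subcubes, for which $\dt(f) = m^{\Omega(\log m)}$.
\end{thm}

Several ingredients have earlier sources.
Applying the union bound to a cover under the uniform measure,
and measuring progress by the numbers of surviving terms,
both occur in \cite{EH, FK}.
Counting surviving pairs of terms occurs in \cite{FK, DHK}.
Biased product measures are used for set-pair inequalities in \cite{Tuza}.
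Reading the relative sizes of two subtrees as probabilities
is familiar from branching heuristics \cite{Kullmann}
and from the Prover--Delayer game of \cite{BGL}.
What we add is the use of these probabilities, for all variables at once,
as the biases in the union bound.

\section{Notation and preliminaries}
We write $[n]$ for $\{1, \ldots, n\}$ and $\rho \cup v$ for $\rho \cup \{v\}$.
Families are finite, and their members are counted with multiplicity.

\begin{define} [Clash and Survivors]
  Two sets of literals $S$ and $T$ \emph{clash} if
  $v \in S$ and $\overline v \in T$ for some literal $v$.
  Given a family $\cH$ of sets of literals and a term $\rho$,
  the \emph{survivors} $\cH_\rho$ are the members of $\cH$
  that do not clash with $\rho$.
  A pair disjoint from $\rho$, and each of its literals, is \emph{free} at $\rho$.
\end{define}
\noindent
In the language of clutters, passing from $\rho$ to $\rho \cup v$
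deletes $\overline v$ and contracts $v$,
except that we never discard subsumed sets.

Progress will be measured by the function
\[
\ell(0) := 0, \qquad \ell(m) := 1 + \ln m \quad \text{for integers } m \ge 1.
\]

\begin{lemma} [Basic properties]
  \label{lem:basic}
  Let $\cH$ be a family of sets of literals and let $\rho$ be a term.
  \begin{enumerate}
  \item
    Two terms clash if and only if no selection contains both.
  \item
    If $S \in \cH_\rho$, then every literal of $S \setminus \rho$ is free at $\rho$.
  \item
    If $v$ is free at $\rho$, then $\cH_{\rho \cup v}$ consists of
    the members of $\cH_\rho$ that do not contain $\overline v$.
  \item
    If $\cH$ is a cover, then every selection containing $\rho$
    contains a member of $\cH_\rho$.
  \item
    For integers $0 \le m' \le m$ with $m \ge 1$ we have
    $\ell(m) - \ell(m') \ge (m - m')/m$.
  \end{enumerate}
\end{lemma}
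\begin{proof}
  The first four statements are immediate from the definitions.
  The last one reads $\ell(m) \ge 1$ when $m' = 0$.
  Otherwise it is the inequality $-\ln y \ge 1 - y$ at $y = m'/m$.
\end{proof}

\section{Outline of the results}
It helps to see where the factor $\log n$ in \cite{EH} comes from.
A uniformly random selection contains one of the $N$ terms,
so some term has at most $\log N$ literals.
One of these literals eliminates a $1/\log N$ fraction of the opposite terms,
and we query it.
Only one of the two answers is known to make progress.
Every path has $O(\log^2 N)$ such answers,
and specifying their positions costs $\log n$ bits each.
We look instead for a query whose two answers, taken together, pay for the branching.

\begin{define} [Admissible potential]
  A \emph{potential} is a function $\Psi$ from terms to $[1, \infty)$.
  The \emph{weight} of a literal $v$ that is free at $\rho$ is
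  \[
  w_\rho(v) := \Psi(\rho \cup v)/\Psi(\rho).
  \]
  For a family of terms $\cH$ put
  \[
  W_\rho(\cH) := \sum_{S \in \cH_\rho} \; \prod_{v \in S \setminus \rho} w_\rho(v).
  \]
  We call $\Psi$ \emph{admissible} if there is a cover $\cH$ such that
  $W_\rho(\cH) < 1$ for every term $\rho$ with $\Psi(\rho) > 1$.
\end{define}

\begin{thm}
  [Decomposition theorem]
  \label{thm:decomposition}
  For every admissible potential $\Psi$ there is a decision tree
  with at most $\Psi(\emptyset)$ leaves
  in which every leaf $\rho$ satisfies $\Psi(\rho) = 1$.
\end{thm}
\noindent
Neither the number of pairs nor the sizes of the terms enter the bound.

The next lemma supplies the potentials that we need.
\begin{lemma}
  \label{lem:weight}
  Let $\cA$ be a family of terms and $\cB$ a family of sets of literals,
  such that every member of $\cA$ clashes with every member of $\cB$.
  Put
  \[
  \Psi(\rho) := \exp\bigl(\ell(|\cA_\rho|) \cdot \ell(|\cB_\rho|)\bigr).
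  \]
  Then $W_\rho(\cA) \le 1/e$ whenever $\Psi(\rho) > 1$.
\end{lemma}
\begin{proof}
  Write $\alpha = |\cA_\rho|$ and $\beta = |\cB_\rho|$.
  Both are positive because $\Psi(\rho) > 1$.
  For a free literal $v$, let $\kappa(v)$ be the fraction of the members of
  $\cB_\rho$ that contain $\overline v$.
  Since $|\cA_{\rho \cup v}| \le \alpha$, Lemma~\ref{lem:basic} (3) and (5) give
  \[
  \ln w_\rho(v)
  \le \ell(\alpha)\bigl(\ell(|\cB_{\rho \cup v}|) - \ell(\beta)\bigr)
  \le -\ell(\alpha)\,\kappa(v).
  \]
  Now fix $S \in \cA_\rho$.
  Every $B \in \cB_\rho$ contains $\overline v$ for some $v \in S$,
  and $v \notin \rho$ because $B$ does not clash with $\rho$.
  Hence $\sum_{v \in S \setminus \rho} \kappa(v) \ge 1$, and
  \[
  \prod_{v \in S \setminus \rho} w_\rho(v) \le e^{-\ell(\alpha)} = \frac{1}{e\alpha}.
  \]
  Summing over the $\alpha$ members of $\cA_\rho$ proves the lemma.
\end{proof}

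For the lower bounds we use two constructions.
Let $G_{s,t}$ be the graph obtained from the matching $sK_2$
by replacing every vertex with $t$ non-adjacent copies,
so that $G_{s,t}$ has $s$ components, each a copy of $K_{t,t}$.
Let $f_{s,t}$ have one variable per vertex,
and take the value $1$ when the vertices set to $1$ span an edge.
\begin{thm}
  [Matching theorem]
  \label{thm:matching}
  For all $s, t \ge 1$ we have
  $\dnf(f_{s,t}) \le st^2$, $\cnf(f_{s,t}) \le 2^s$ and $\dt(f_{s,t}) \ge t^s$.
\end{thm}

\begin{thm}
  [Partition theorem]
  \label{thm:partition}
  For every $h \ge 1$ there is a partition of a cube
  into at most $3^{9h}$ subcubes such that the function $g$
  sending a point to its part satisfies $\dt(g) \ge 3^{h^2}$.
\end{thm}

The results of the introduction now follow quickly.
\begin{proof}
  [Proof of Theorem~\ref{thm:main}]
  Let $\cA$ and $\cB$ be families of at most $a$ and $b$ terms
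  whose subcubes have unions $f^{-1}(1)$ and $f^{-1}(0)$.
  Together they form a cover,
  and every member of $\cA$ clashes with every member of $\cB$.
  The potential $\Psi$ of Lemma~\ref{lem:weight} is symmetric in $\cA$ and $\cB$,
  so the lemma applies to both families and gives
  \begin{equation}
    \label{eq:slack}
    W_\rho(\cA \cup \cB) \le 2/e < 1 \quad \text{whenever } \Psi(\rho) > 1.
  \end{equation}
  Thus $\Psi$ is admissible.
  At a leaf $\rho$ of the tree from Theorem~\ref{thm:decomposition},
  one of $\cA_\rho$ and $\cB_\rho$ is empty,
  so $f$ is constant on the selections containing $\rho$.
  Therefore
  \[
  \dt(f) \le \Psi(\emptyset) \le \exp\bigl((1 + \ln a)(1 + \ln b)\bigr)
  = e \cdot ab \cdot a^{\ln b}.
  \]

  For the lower bound apply Theorem~\ref{thm:matching} with
  $s = \lfloor \log b \rfloor$ and $t = \lfloor \sqrt{a/\log a} \rfloor$.
  Here $2^s \le b$, and $st^2 \le a$ because $s \le \log a$.
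  If $a \ge 16$, then $t \ge 2$ and $\log t = \Omega(\log a)$.
  The finitely many remaining cases of the last assertion
  follow from $D(a,b) \ge 2$.
\end{proof}

\begin{proof}
  [Proof of Theorem~\ref{thm:many}]
  Let $\cA$ be the cover formed by the $m$ terms,
  and label each term with the value of $f$ on its subcube.
  Terms with different labels clash.
  Let $\cB$ have one member $S \cup S'$ for every unordered pair
  $S, S' \in \cA$ with different labels.
  The label of any $T \in \cA$ differs from that of $S$ or that of $S'$,
  so $T$ clashes with $S \cup S'$.
  By Lemma~\ref{lem:weight} the corresponding potential is admissible.

  Let $\rho$ be a leaf of the resulting tree.
  Since $\cA$ is a cover, $\cA_\rho$ is not empty, and hence $\cB_\rho$ is.
  So all members of $\cA_\rho$ have the same label,
  and the tree computes $f$ by Lemma~\ref{lem:basic} (4).
  It has at most $\exp(\ell(m)\ell(m^2)) = (em)^{1 + 2\ln m}$ leaves.

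  The lower bound is Theorem~\ref{thm:partition}
  with $h = \lfloor (\log_3 m)/9 \rfloor$.
\end{proof}

\section{Decomposition, Matching and Partition theorems}
The main tool is a random selection in which every pair has its own bias.
\begin{lemma}
  [Biased selection]
  \label{lem:selection}
  Let $\cH$ be a cover, let $\rho$ be a term,
  and give every literal $v$ that is free at $\rho$ a weight $w(v) > 0$.
  Suppose $\theta \in (0, 1]$ and $w(v) + w(\overline v) \ge \theta$
  for every free pair $\{v, \overline v\}$. Then
  \[
  \sum_{S \in \cH_\rho} \; \prod_{v \in S \setminus \rho} w(v) \;\ge\; \theta^{\,n}.
  \]
\end{lemma}
\begin{proof}
  Extend $\rho$ to a selection by choosing one literal from every free pair,
  independently, where $v$ is chosen with probability
  \[
  p(v) := \frac{w(v)}{w(v) + w(\overline v)} \le \frac{w(v)}{\theta}.
  \]
  The selection always contains a member of $\cH_\rho$.
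  A given $S \in \cH_\rho$ is a term,
  so the literals of $S \setminus \rho$ lie in distinct free pairs,
  and there are at most $n$ of them.
  By the union bound,
  \[
  1 \le \sum_{S \in \cH_\rho} \; \prod_{v \in S \setminus \rho} p(v)
  \le \theta^{-n} \sum_{S \in \cH_\rho} \; \prod_{v \in S \setminus \rho} w(v).
  \qedhere
  \]
\end{proof}

\begin{proof}
  [Proof of the Decomposition Theorem~\ref{thm:decomposition}]
  Let $\cH$ be a cover witnessing that $\Psi$ is admissible.
  We show that below every term $\rho$ one can grow a tree
  with at most $\Psi(\rho)$ leaves, all of potential $1$.
  The induction is on the number of pairs free at $\rho$.

  If $\Psi(\rho) = 1$, make $\rho$ a leaf.
  Otherwise $W_\rho(\cH) < 1$.
  The conclusion of Lemma~\ref{lem:selection}
  therefore fails for $w = w_\rho$ and $\theta = 1$,
  so there is a free pair $\{v, \overline v\}$ with
  $w_\rho(v) + w_\rho(\overline v) < 1$.
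  In particular, this case cannot occur when no pair is free.
  Query that pair, and apply the induction hypothesis to
  $\rho \cup v$ and $\rho \cup \overline v$.
  The number of leaves is at most
  \[
  \Psi(\rho \cup v) + \Psi(\rho \cup \overline v)
  = \bigl(w_\rho(v) + w_\rho(\overline v)\bigr)\Psi(\rho) \le \Psi(\rho).
  \qedhere
  \]
\end{proof}

\begin{proof}
  [Proof of the Matching Theorem~\ref{thm:matching}]
  The $st^2$ edges give a DNF.
  The function vanishes exactly when, in every component,
  one of the two sides is entirely $0$.
  This describes $f_{s,t}^{-1}(0)$ as a union of $2^s$ subcubes.

  Fix a tree computing $f_{s,t}$.
  Given $\tau \in [t]^s$, walk down from the root as follows.
  For each $i$, answer $1$ to the $\tau_i$-th query made in the $i$-th component,
  and answer $0$ to all other queries.
  At the leaf reached, every component has at most one vertex set to $1$.
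  Setting the unqueried variables to $0$ gives the value $0$,
  so setting them to $1$ must give the value $0$ as well.
  Hence in every component one whole side has been queried and answered $0$.
  At least $t \ge \tau_i$ queries were thus made in the $i$-th component,
  and $\tau_i$ is the position of the only answer $1$ among them.
  The leaf determines $\tau$, so there are at least $t^s$ leaves.
\end{proof}

\begin{proof}
  [Proof of the Partition Theorem~\ref{thm:partition}]
  Let $\Gamma$ be the complete ternary tree of height $h$,
  with the children of each inner vertex indexed by $\mathbb{Z}_3$.
  The \emph{predecessor} of child $c$ is child $c - 1$.
  Put $t = 3^h$ and attach $(h+1)t$ variables to every leaf of $\Gamma$.
  The total number of variables is $n = (h+1)9^h \le 3^{3h}$,
  and we fix a linear order on them.
  For a vertex $u$ of $\Gamma$ let $V(u)$ be the set of variables below $u$.
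  Call $u$ \emph{occupied} in a point $x$ if $x$ has a $1$ in $V(u)$,
  and \emph{empty} otherwise.

  The point $0$ forms a part by itself.
  Every other point $x$ defines a descent from the root of $\Gamma$.
  The descent stops at a leaf,
  or at a vertex all three of whose children are occupied.
  At any other occupied vertex, exactly one child is occupied
  and has an empty predecessor, and the descent moves to that child.
  If it stops at a leaf $u$, record the first $1$ of $x$ in $V(u)$.
  If it stops at an inner vertex $u$,
  record the first $1$ below each of the three children of $u$.
  Two points belong to the same part if they have the same record.

  The record determines $u$, and it consists of one or three variables.
  So there are at most $1 + n + \binom{n}{3} \le n^3 \le 3^{9h}$ parts.
  A point has a given record exactly when both of the following hold:
  \begin{enumerate}
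  \item
    each recorded variable is $1$,
    and the earlier variables of the set in which it was recorded are $0$;
  \item
    every vertex on the path from the root to $u$, other than the root,
    has an empty predecessor.
  \end{enumerate}
  Indeed, these conditions are necessary.
  They are sufficient because the first one makes every vertex of the path occupied,
  and then the second one forces the descent along the path.
  Both conditions only fix the values of variables, so every part is a subcube.

  Now fix a decision tree computing $g$, and let
  $\tau = (\tau_0, \ldots, \tau_h) \in [t]^{h+1}$.
  We answer the queries in phases $0, \ldots, h$.
  Phase $j$ has a target $u_j$ at depth $j$ in $\Gamma$, and $u_0$ is the root.
  During phase $j$ we answer $1$ to the $\tau_j$-th query of that phase
  that falls in $V(u_j)$, and this answer ends the phase.
  All other queries are answered $0$.
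  If $j < h$ and the $1$ lies below child $c_j$ of $u_j$,
  then $u_{j+1}$ is child $c_j - 1$ of $u_j$.
  After phase $h$ all answers are $0$.

  We claim that all phases are completed.
  Suppose a leaf of the decision tree is reached during phase $j$.
  Since $V(u_j) \subseteq V(u_i)$ for $i \le j$,
  fewer than $(j+1)t \le |V(u_j)|$ variables of $V(u_j)$ have been queried.
  Pick an unqueried $z \in V(u_j)$.
  Let $x$ be the point whose ones are the $j$ variables answered $1$,
  and let $x'$ be $x$ with $z$ changed to $1$.
  Both points reach this leaf, so $g(x) = g(x')$.

  If $j = 0$, then $x = 0 \ne x'$, a contradiction. Let $j \ge 1$.
  For $i \le j - 2$, in both points the children $c_i$ and $c_i - 1$ of $u_i$
  are occupied and the third child is empty,
  so both descents pass from $u_i$ to $u_{i+1}$.
  At $u_{j-1}$ the only child occupied in $x$ is $c_{j-1}$,
  and the descent of $x$ moves there.
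  In $x'$ the child $u_j$ is also occupied and its predecessor is empty,
  so the descent of $x'$ moves to $u_j$.
  The two descents stop at different vertices, contradicting $g(x) = g(x')$.

  Finally, let $\tau \ne \tau'$ first differ in position $j$,
  say $\tau_j < \tau'_j$.
  The two walks agree up to the query that ends phase $j$ for $\tau$,
  and there they give different answers.
  So the tree has at least $t^{h+1} \ge 3^{h^2}$ leaves.
\end{proof}

\section{Applications}
Our first application is to resolution.
A CNF formula is \emph{hitting} if every two of its clauses clash.
The assignments falsifying a clause form a subcube,
so an unsatisfiable hitting formula is the same thing as
a partition of the cube into subcubes.
We use the standard fact that the least number of leaves
in a tree-like resolution refutation of a formula
equals the least number of leaves in a decision tree
that finds a falsified clause, see \cite[Chapter 18]{Jukna}.
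For a hitting formula the falsified clause is unique,
so such a tree is one that computes the function sending a point to its part.

Theorem~\ref{thm:many} therefore shows that
every unsatisfiable hitting formula with $m$ clauses
has a tree-like refutation with at most $(em)^{1 + 2\ln m}$ leaves.
Theorem~\ref{thm:partition} gives formulas that need $m^{\Omega(\log m)}$ leaves.
The upper bound extends to the proof system \textsc{Hitting} of \cite{FHRSV},
in which a refutation of a formula $F$ is an unsatisfiable hitting formula
each of whose clauses contains a clause of $F$.
Indeed, a tree that finds the falsified clause of the refutation
also finds a falsified clause of $F$.
So the worst-case cost of simulating \textsc{Hitting} refutations with $m$ clauses
by tree-like resolution is $m^{\Theta(\log m)}$.

The second application is to clutters.
Let $\cH$ be a clutter other than $\emptyset$ and $\{\emptyset\}$,
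and let $\bl(\cH)$ be its blocker, the family of its minimal transversals.
The function that tests whether a set contains an edge of $\cH$
has a DNF with $|\cH|$ terms and a CNF with $|\bl(\cH)|$ clauses.
Setting a variable to $0$ deletes a vertex, and setting it to $1$ contracts it.
Hence, by repeatedly splitting a minor into its deletion and its contraction
at a well-chosen vertex, one can reduce $\cH$ to at most
\[
e \cdot |\cH| \cdot |\bl(\cH)| \cdot |\cH|^{\ln |\bl(\cH)|}
\]
copies of the trivial clutters $\emptyset$ and $\{\emptyset\}$.
By Theorem~\ref{thm:matching} the order of the exponent cannot be improved,
even for bipartite graphs.

Finally, given the DNF and the CNF,
the tree of Theorem~\ref{thm:main} can be built
with polynomial work at every node.
Consider a node $\rho$ with $\Psi(\rho) > 1$,
and let $\theta < 1$ be the least value of
$w_\rho(v) + w_\rho(\overline v)$ over the free pairs.
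By Lemma~\ref{lem:selection} and (\ref{eq:slack}) we have $\theta^n \le 2/e$,
and so $\theta \le 1 - 1/(4n)$.
Each weight is an explicit function of four counts of surviving terms.
It suffices to estimate the total weight of every free pair to within $1/(8n)$
and to query the pair with the smallest estimate.
Its true weight is at most $1$,
which is all that the proof of Theorem~\ref{thm:decomposition} requires.

\end{document}
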